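# Multiplicative chaos and extreme values for CUE fields with slow Fourier decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be a Haar unitary matrix of size $n$ and let $f$ be a real function with $f_k=\mathcal O(|k|^{-1})$. We study the Toeplitz determinant $D_n(e^f)$ and the field $\operatorname{Tr}f(e^{-i\eta}U)$ without assuming that $f$ is small. We show that $\log D_n(e^f)$ stays within a bounded distance of its quadratic approximation if and only if $e^f$ is a Muckenhoupt $A_\infty$ weight. Under this condition the exponential of the field converges to Gaussian multiplicative chaos in the whole subcritical phase and, when $|kf_k|$ is constant, at the critical point. This solves a problem of Bradinoff and Duits. If $f$ is Hölder continuous and $|kf_k|=\kappa$, the maximum of the field, centered by $\kappa(2\log n-\frac32\log\log n)$, converges to a randomly shifted Gumbel law that depends only on $\kappa$.

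## 1. Introduction

We identify the unit circle $\mathbb T$ with $\mathbb R/2\pi\mathbb Z$, write $z=e^{i\theta}$, and give $\mathbb T$ total mass one. For $w\in L^1(\mathbb T)$ with Fourier coefficients $w_k$, let $D_n(w)=\det(w_{j-k})_{j,k=1}^n$. Throughout the paper $f$ is real-valued and satisfies

$$f_0=0,\qquad |f_k|\le \kappa/|k|\quad(k\ne0).\tag{1.1}$$

Let $e^{i\theta_1},\dots,e^{i\theta_n}$ be the eigenvalues of a matrix $U$ from the Circular Unitary Ensemble (CUE), and put $X(g)=\sum_jg(\theta_j)$. Then

$$\mathbb E\,e^{X(g)}=D_n(e^g),\qquad \operatorname{Cov}(X(g),X(h))=\sum_{k\in\mathbb Z}\min(|k|,n)\,g_kh_{-k}.$$

Our main object is the field

$$\Phi_n(\eta)=\operatorname{Tr}f(e^{-i\eta}U)=X(f^\eta),\qquad f^\eta=f(\cdot-\eta).$$

### 1.1. Beyond the Strong Szegő Limit Theorem

Define the remainder $F_n(f)$ by

$$D_n(e^f)=\exp\Big(\sum_{k\ge1}\min(k,n)|f_k|^2\Big)F_n(f).$$

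For $f\in H^{1/2}$, the Strong Szegő Limit Theorem says that $F_n(f)\to1$. For Fisher–Hartwig symbols $F_n(f)$ is bounded [DIK]. This remains true when singularities with nonnegative root exponents merge, by work of Claeys–Krasovsky [CK] and Fahs [Fa].

Bradinoff and Duits [BD] showed that the decay (1.1) is what lies behind this boundedness. When the analytic and anti-analytic parts of $f$ are bounded, they proved that $F_n(tf)$ is bounded above and below for small $t$. For a wider class they bounded each Taylor coefficient of $\log F_n(tf)$.

### 1.2. Multiplicative chaos and extreme values

The choice $f=\log|1-z|$ gives the logarithm of the characteristic polynomial. Its exponential converges to subcritical Gaussian multiplicative chaos, by Webb [We] and Nikula–Saksman–Webb [NSW]; see [LNPZ] for recent work at criticality. The behavior of its maximum was predicted by Fyodorov–Hiary–Keating [FHK]. The leading order, the second order, tightness and convergence in law were proved in [ABB], [PZ1], [CMN] and [PZ2], respectively. These works use Fisher–Hartwig asymptotics or the Szegő recursion for the characteristic polynomial. Neither is available for general $f$.

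Every $f$ with $|kf_k|=\kappa$ gives an asymptotically log-correlated field. In [BD] the problem is posed of proving convergence to multiplicative chaos for these fields at small coupling, and it is suggested that smallness can be relaxed.

### 1.3. Informal discussion of main results

We determine exactly when $F_n(f)$ is bounded, and we solve the problem of [BD] up to and including the critical coupling. For Hölder continuous $f$ we also prove convergence of the centered maximum. Such a field has no singularities, and its fine structure near one point can depend on all the eigenvalues. Thus the Fyodorov–Hiary–Keating picture is not special to the characteristic polynomial, for which we claim nothing new.

## 2. Statement of main results

### 2.1. Toeplitz determinants

Let $\operatorname{av}_I$ denote the average over an arc $I$. A weight $w$ belongs to $A_\infty$ if and only if [Hr]

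$$[w]:=\sup_I\ \operatorname{av}_I(w)\exp(-\operatorname{av}_I\log w)<\infty .$$

**Theorem 2.1.** *Suppose $f$ satisfies (1.1) and $e^f\in L^1$. There are $c,C>0$, depending only on $\kappa$, such that*

$$\inf_nF_n(f)\ge c,\qquad c\,[e^f]\le\sup_nF_n(f)\le\exp(C[e^f]).$$

*In particular, $\log F_n(f)$ is bounded if and only if $e^f\in A_\infty$.*

If $f$ is bounded, the theorem applies to $\sum_is_if^{\eta_i}$ for all real $s_i$, uniformly in the $\eta_i$. This removes the smallness condition from the mixed moment estimate of [BD].

### 2.2. Multiplicative chaos

Let $\xi_k$ be independent standard complex Gaussians, with $\mathbb E|\xi_k|^2=1$. Set

$$\nu_n(d\eta)=\frac{e^{\Phi_n(\eta)}}{D_n(e^f)}\,d\eta,\qquad \mu_m(d\eta)=\exp\sum_{k=1}^m\Big(2\operatorname{Re}\big(\sqrt k f_k\xi_ke^{-ik\eta}\big)-k|f_k|^2\Big)\,d\eta .$$

The coupling constant is absorbed into $f$. The martingale $\mu_m$ converges weakly, almost surely, to the multiplicative chaos $\mu$.

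**Theorem 2.2.** *Suppose $f$ satisfies (1.1) and $e^f\in A_\infty$.*

1. *If $\limsup_n\frac1{\log n}\sum_{k=1}^nk|f_k|^2<1$, then $\mathbb E\mu(\mathbb T)=1$ and $\nu_n\to\mu$ in law.*
2. *If $\sum_{k=1}^nk|f_k|^2=\log n+\mathcal O(1)$ and $\sqrt{\log m}\,\mu_m$ converges in law, then $\sqrt{\log n}\,\nu_n$ converges in law to the same limit.*

When $|kf_k|=1$, Junnila and Saksman [JS] proved that $\sqrt{\log m}\,\mu_m$ converges in probability to a nontrivial measure, the critical chaos on the circle. (Their field has an extra independent constant mode, which factors out.) This gives the following.

**Corollary 2.3.** *Suppose $|kf_k|=\kappa$ and $e^{sf}\in A_\infty$. The latter holds for every real $s$ if $f$ is bounded. Then $e^{s\Phi_n}d\eta/\mathbb Ee^{s\Phi_n(0)}$ converges in law to the subcritical chaos when $|s|\kappa<1$. After multiplication by $\sqrt{\log n}$, it converges to the critical chaos when $|s|\kappa=1$.*

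By Theorem 2.1, the normalizing constant is comparable to $n^{s^2\kappa^2}$.

### 2.3. The maximum

The Gaussian field with the same covariance as $\Phi_n$ is

$$G_n(\eta)=2\operatorname{Re}\sum_{k\ge1}\sqrt{\min(k,n)}\,f_k\xi_ke^{-ik\eta}.$$

**Theorem 2.4.** *Suppose $f$ satisfies (1.1) and is Hölder continuous with some positive exponent. There are $c,C>0$ such that, for all $\psi\in C_b^3(\mathbb R)$,*

$$\big|\mathbb E\psi(\max\Phi_n)-\mathbb E\psi(\max G_n)\big|\le Cn^{-c}\|\psi\|_{C^3}.$$

*If moreover $|kf_k|=\kappa>0$, then*

$$\kappa^{-1}\max_{\mathbb T}\Phi_n-2\log n+\tfrac32\log\log n\ \longrightarrow\ \mathcal G+\mathcal Y$$

*in law. Here $\mathcal G$ is a standard Gumbel variable, and $\mathcal Y$ is an independent random variable whose law does not depend on $f$.*

**Remark 2.5.** We do not identify the law of $\mathcal Y$. We also do not treat the maximum for symbols that are not Hölder continuous.

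### 2.4. Overview of the proofs

There are three ingredients.

1. *A relative Szegő estimate.* Adding a trigonometric polynomial of degree $m$ to the exponent changes $\log D_n$ by the Gaussian prediction, up to $\mathcal O(m/n)$. We obtain this from prediction theory. Relative asymptotics for a fixed perturbation were studied by Duits–Kozhan [DK].

2. *A second moment argument with a barrier.* This follows Berestycki [Be], and the subcritical criteria for nearly Gaussian fields in [LOS, CFLW]. To reach criticality, we test the barrier at only a power of $\log\log n$ many scales. Real exponential moments then suffice.

3. *Stein's method at the microscopic scale.* For highly oscillating linear statistics we solve the Poisson equation of Dyson's generator explicitly. This generator underlies the treatment of low traces by Döbler–Stolz [DS]. We smooth the maximum as in [CCK].

### 2.5. Overview of the rest of the paper

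Section 3 gives examples and Section 4 collects preliminaries. Theorems 2.1, 2.2 and 2.4 are proved in Sections 5, 6 and 7.

## 3. Examples

### 3.1. Continuous symbols

The series $\sum_{k\ge1}k^{-1}\cos(k\theta+\vartheta_k)$ has $|kf_k|=1/2$. It is Hölder continuous for $\vartheta_k=k^\gamma$ with $0<\gamma<1$, and for $\vartheta_k=k\log k$ [Zy, Ch. V]. The same holds almost surely for independent uniform phases or random signs [Ka]. All our results apply to these symbols.

### 3.2. Singular symbols

Let $f=b+\sum_j2\alpha_j\log|z-z_j|$, where $b$ is real, of mean zero and of bounded variation, and the $\alpha_j\ge0$ are summable. On any arc, $\log|z-z_j|$ exceeds its average by at most an absolute constant. Hence $\kappa$ and $[e^f]$ are bounded in terms of $\sum\alpha_j$ and the variation of $b$. Theorem 2.1 therefore gives the estimate of [Fa] uniformly in both the positions and the number of the singularities.

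If $b=0$ and the $z_j$ are distinct, the condition in Theorem 2.2(1) is $\sum\alpha_j^2<1$. The points $z_j$ may be dense.

## 4. Preliminaries

### 4.1. Standard estimates

We write $p_k=\operatorname{Tr}U^k$, and $h^{[N]}$ for the Fourier sum of $h$ over $|k|\le N$. We also set

$$\langle u,v\rangle=\sum_k|k|u_kv_{-k},\qquad \phi(x)=e^x-1-x .$$

The identity $\phi(a+b)=e^b\phi(a)+\phi(b)+a(e^b-1)$ gives

$$\phi(a+b)\le e^{|b|}\big(\phi(a)+a^2+b^2\big).\tag{4.1}$$

For real $h$, the inequalities of Jensen and Hadamard give

$$0\le\log D_n(e^h)-nh_0\le n\int\phi(h).\tag{4.2}$$

For real continuous $h$ we have the classical bound (see [JL])

$$\log D_n(e^h)\le nh_0+\tfrac12\langle h,h\rangle.\tag{4.3}$$

Divide $\mathbb T$ into $n$ equal arcs, and let $\mathcal N$ be the largest number of eigenvalues in one of them. By (4.2), $\mathbb Ee^{\mathcal N}\le Cn$. Hence $\|\mathcal N\|_q\le C_q\log n$ for $n\ge2$.

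We use two facts about traces.

* The moment $\mathbb E\prod_{k\ge1}p_k^{a_k}\bar p_k^{\,b_k}$ is unchanged when $p_k$ is replaced by $\sqrt k\xi_k$, provided $\sum ka_k\le n$ and $\sum kb_k\le n$. This is the Diaconis–Shahshahani theorem; see [DE].
* The total variation distance between $(p_k)_{1\le k\le n^{1/3}}$ and $(\sqrt k\xi_k)_{1\le k\le n^{1/3}}$ tends to zero [JL].

### 4.2. A Poincaré inequality

The first inequality below is a spectral gap estimate for resampling one point of a determinantal process; compare [AOR]. We give a direct proof.

**Lemma 4.1.** *Let $Y$ and $Y'$ be bounded symmetric functions of $n$ and $n-1$ angles. Let $Y^{(j)}$ be $Y'$ evaluated with $\theta_j$ omitted, and let $\Gamma=\sum_j|Y-Y^{(j)}|^2$. Then*

$$\operatorname{Var}Y\le\mathbb E\Gamma,\qquad \|Y-\mathbb EY\|_q\le C_q\|\sqrt\Gamma\|_q\quad(q=2,4,8,\dots).$$

*Proof.* For $S\subset\mathbb Z$ of size $n$, let $\Omega_S=n!^{-1/2}\det(e^{ia\theta_j})_{a\in S,\,j\le n}$. These functions form an orthonormal basis of the antisymmetric functions. With $S_0=\{0,\dots,n-1\}$ and $\Omega=\Omega_{S_0}$, the eigenvalue density is $|\Omega|^2$.

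Write $Y\Omega=\sum c_S\Omega_S$, so that $\operatorname{Var}Y=\sum_{S\ne S_0}|c_S|^2$. Let $\Pi$ project, in the variable $\theta_1$, onto the frequencies outside $S_0$. Since $\Pi(Y^{(1)}\Omega)=0$,

$$\frac1n\operatorname{Var}Y\le\sum_S\frac{|S\setminus S_0|}n|c_S|^2=\|\Pi(Y\Omega)\|_2^2\le\mathbb E|Y-Y^{(1)}|^2 .$$

Now center $Y$ and apply this inequality to $|Y|^{q/2}$. We get

$$\mathbb E|Y|^q\le(\mathbb E|Y|^{q/2})^2+C_q\,\mathbb E\big[(|Y|+\sqrt\Gamma)^{q-2}\Gamma\big].$$

Young's inequality and induction on $q$ finish the proof. ∎

## 5. Bounds on Toeplitz determinants

### 5.1. A relative Szegő estimate

Let $u$ be real with $u,e^u\in L^1$. Denote by $\mathbb E_u$ the CUE expectation tilted by $e^{X(u)}$. Its one-point density is $e^u\sum_{j<n}|\varphi_j|^2$, where the $\varphi_j$ are the orthonormal polynomials of $e^u$. Put

$$\varepsilon_j(u)=e^{-u_0}\min\Big\{\int|P|^2e^u:\ \deg P\le j,\ P(0)=1\Big\}-1 .$$

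The minimum equals $D_{j+1}(e^u)/D_j(e^u)$, and $\varepsilon_j(u)$ decreases to zero by Szegő's theorem [Si].

**Lemma 5.1.** *For $1\le|k|\le n$,*

$$\big|\mathbb E_up_k-|k|u_{-k}\big|\le|k|\,\varepsilon_{n-|k|}(u).$$

*Proof.* We may take $k>0$ and $u_0=0$. Both sides are continuous when $u$ and $e^u$ vary in $L^1$, so we may also assume that $u$ is a trigonometric polynomial.

Let $\mathsf D=\exp\sum_{l\ge1}u_lz^l$, so that $|\mathsf D|^2=e^u$. Let $q_j$ be the orthogonal projection of $1$ onto $\mathcal H_j=\{\mathsf DP:\deg P\le j\}$ in $L^2$, whose inner product we write as $(\cdot,\cdot)$. Since $(\mathsf DP,1)=P(0)$, the polynomial $q_j/\mathsf D$ is the reproducing kernel at $0$. This kernel is a multiple of the reversed polynomial $\varphi_j^*$. Therefore

$$a_j:=\|q_j\|_2^2=\frac1{1+\varepsilon_j(u)},\qquad |q_j|^2=a_j|\varphi_j|^2e^u .$$

Let $j\ge k$. Since $z^kq_j\in\mathcal H_{j+k}$, we have $(z^kq_j,q_{j+k})=(z^kq_j,1)=0$. Also $z^kq_{j-k}\in\mathcal H_j$ is orthogonal to $q_{j+k}-q_j$. Hence

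$$|(z^kq_j,q_j)|=\big|\big(z^k(q_j-q_{j-k}),\,q_{j+k}-q_j\big)\big|\le\tfrac12(a_{j+k}-a_{j-k}).$$

Summing over $j\ge n$ gives

$$\sum_{j\ge n}\Big|\int z^k|\varphi_j|^2e^u\Big|\le k\,\frac{1-a_{n-k}}{a_{n-k}}=k\,\varepsilon_{n-k}(u).$$

It remains to see that $\mathbb E_up_k\to ku_{-k}$ as $n\to\infty$. Let $v$ be a real trigonometric polynomial of mean zero. By the Strong Szegő Limit Theorem, the convex functions $t\mapsto\log D_n(e^{u+tv})$ converge to $\frac12\langle u+tv,u+tv\rangle$. So their derivatives $\mathbb E_uX(v)$ at zero converge to $\langle u,v\rangle$. ∎

Let $\mathcal P(m,\kappa)$ be the set of real trigonometric polynomials of degree at most $m$ that satisfy (1.1). For real $h$ put

$$\mathcal A_n(h)=n\int\big(\phi(h)+h^2\big).$$

**Lemma 5.2.** *If $g\in\mathcal P(n,\kappa)$, $h_0=0$ and $j\ge n/2$, then*

$$\varepsilon_j(g+h)\le e^{C(1+\kappa^2)}\,\frac{1+\mathcal A_n(h)}n ,$$

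*where $C$ is absolute.*

*Proof.* Put $b_y=g-g^y$ for $|y|\le\pi$. Its Fourier coefficients are at most $\kappa\min(2/|k|,|y|)$. Hence, for some integer $1\le r\le C(1+\kappa)$,

$$e^{|b_y|}\le(2+n|y|)^r,\qquad\|b_y\|_2^2\le C\kappa^2|y|.\tag{5.1}$$

Let $\mathcal J$ be the multiple of $(\sin(ay/2)/\sin(y/2))^{4r}$ with integral one, where $a=\lfloor n/4r\rfloor+1$. Its degree is at most $n/2$, so $\mathcal J(0)\le2n$. Also $\mathcal J(y)\le\mathcal J(0)\min\big(1,(4\pi r/(n|y|))^{4r}\big)$. It follows that

$$\int\mathcal J(y)(2+n|y|)^{r+1}dy\le(Cr)^{r+2},\qquad\mathcal J(0)\ge cn/r.\tag{5.2}$$

The positive trigonometric polynomial $Q=\mathcal J*e^{-g}$ has $\int\log Q\ge0$, by Jensen's inequality. By the Fejér–Riesz theorem, $Q=|P|^2$ with $\deg P\le n/2$ and $|P(0)|\ge1$. Since $h+b_y$ has mean zero,

$$1+\varepsilon_j(g+h)\le\int Qe^{g+h}=1+\int\mathcal J(y)\int\phi(h+b_y)\,dy .$$

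Now apply (4.1), (5.1) and (5.2). ∎

**Proposition 5.3.** *Let $u=g+h$ with $g\in\mathcal P(n,\kappa)$ and $h_0=0$. For $m\le n/2$ and $v\in\mathcal P(m,\kappa)$,*

$$\Big|\log\frac{D_n(e^{u+v})}{D_n(e^u)}-\langle u,v\rangle-\tfrac12\langle v,v\rangle\Big|\le e^{C(1+\kappa^2)}\big(1+\mathcal A_n(h)\big)\frac mn .$$

*Proof.* The logarithm equals $\int_0^1\sum_kv_k\,\mathbb E_{u+tv}p_k\,dt$. Apply Lemma 5.1, and then Lemma 5.2 with $g+tv$ in place of $g$. Finally use $\sum_k|kv_k|\le2\kappa m$. ∎

Take $u=h$ and $v=g\in\mathcal P(n/2,\kappa)$. Using (4.2) and $|\langle g,h\rangle|\le\kappa\sqrt n\|h\|_2$, we obtain

$$\big|\log D_n(e^{g+h})-\tfrac12\langle g,g\rangle\big|\le C_\kappa\big(1+\mathcal A_n(h)\big)\qquad(h_0=0).\tag{5.3}$$

By subtracting the mean and using (4.1), the left side also stays bounded whenever $\mathcal A_n(h)+n|h_0|$ does.

### 5.2. Proof of Theorem 2.1

Constants here depend only on $\kappa$. Put $g=f^{[n/2]}$ and $h=f-g$. Then

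$$n\|h\|_2^2\le C,\qquad\|g'\|_\infty\le\kappa n,\qquad\tfrac12\langle g,g\rangle=\sum_{k\ge1}\min(k,n)|f_k|^2+\mathcal O(1).$$

*Upper bound.* Let $\lambda=1+\sqrt n\|h\|_2$. On each of $n$ equal arcs the average of $|h|$ is at most $\lambda$. Take the maximal dyadic subarcs $I$ with $\operatorname{av}_I|h|>\lambda$. Their total length is at most $\|h\|_2^2$, and $\operatorname{av}_I|h|\le2\lambda$. Since $g$ oscillates by at most $C$ on $I$, we have $\operatorname{av}_Ie^h\le C[e^f]$. Outside these arcs $|h|\le\lambda$ almost everywhere, so $\phi(h)\le Ch^2$ there. Thus

$$\mathcal A_n(h)\le C[e^f],\tag{5.4}$$

and (5.3) gives the upper bound.

*Lower bounds.* Put $h^\flat=\min(h,1)$ and $w^\flat=e^{g+h^\flat}$. Then $\mathcal A_n(h^\flat)+n|h^\flat_0|\le Cn\|h\|_2^2$. Hence

$$D_n(e^f)\ge D_n(w^\flat)\ge c\,e^{\langle g,g\rangle/2},$$

which proves $F_n(f)\ge c$.

Let $\varphi_j$ be orthonormal for $w^\flat$. By the extremal property of the Christoffel function, (5.1) and (5.2),

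$$\sum_{j<n}|\varphi_j(x)|^2\ge\frac{\mathcal J(0)}{(\mathcal J*w^\flat)(x)}\ge cn\,e^{-g(x)} .$$

Apply $\prod_j(1+b(\theta_j))\ge\sum_jb(\theta_j)$ with $b=e^f/w^\flat-1\ge0$. This gives

$$\frac{D_n(e^f)}{D_n(w^\flat)}\ge\int(e^f-w^\flat)\sum_{j<n}|\varphi_j|^2\ge cn\int(e^h-e)_+ .$$

Given an arc $I$, choose $n=\lceil1/|I|\rceil$. Then $|\operatorname{av}_Ih|\le C$ and $g$ oscillates by at most $C$ on $I$. So

$$\operatorname{av}_I(e^f)\,e^{-\operatorname{av}_If}\le C\operatorname{av}_Ie^h\le CF_n(f).\qquad∎$$

### 5.3. Removing very high frequencies

**Lemma 5.4.** *If $e^f\in A_\infty$, there are $c,C>0$ such that, for $N\ge n$,*

$$\mathbb E\big|e^{X(f)}-e^{X(f^{[N]})}\big|\le C(n/N)^cD_n(e^f).$$

*Proof.* By the reverse Hölder inequality, $e^{pf}\in A_\infty$ for some $p>1$. Let $u$ be $f$ or $f^{[N]}$, and put $h=u-f^{[n/2]}$. We claim that $\mathcal A_n(ph)\le C$.

For $u=f$ this is (5.4). For $u=f^{[N]}$, the function $h$ differs from the $N$th Fejér mean of $f-f^{[n/2]}$ by at most $2\kappa$ uniformly, and by $CN^{-1/2}$ in $L^2$. The claim then follows from Jensen's inequality and (4.1). In particular, by (5.3), the two determinants $D_n(e^u)$ are comparable.

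Put

$$\delta=(n/N)^{1/8},\qquad r=f-f^{[N]},\qquad\Sigma=\{|r|>\delta\},\qquad\tilde r=r\mathbf 1_{\Sigma^c}.$$

Then $n\|r\|_2^2\le C\delta^8$, $n|\Sigma|\le C\delta^6$ and $n|\tilde r_0|\le C\delta^7$. Hölder's inequality gives $n\int_\Sigma e^h\le C\delta^{1-1/p}$. Define $\lambda$ by $e^{-\lambda}=\delta^{1-1/p}$.

Each of the functions $h\pm\tilde r/\delta$ and $h+\lambda\mathbf 1_\Sigma$ has bounded $\mathcal A_n$ and mean $\mathcal O(1/n)$. By (5.3),

$$\mathbb E_ue^{\pm X(\tilde r)/\delta}\le C,\qquad\mathbb E_ue^{\lambda X(\mathbf 1_\Sigma)}\le C .$$

Hence the event $|X(r)|>\sqrt\delta$ has probability $\mathcal O(\delta^{1-1/p})$ under both tilted measures. On its complement, the ratio of the two exponentials is $1+\mathcal O(\sqrt\delta)$. ∎

## 6. Convergence to multiplicative chaos

We prove both parts of Theorem 2.2 together. Let $a_n=1$ in case (1) and $a_n=\sqrt{\log n}$ in case (2). Constants may depend on $f$, and $n$ is large. A quantity is *negligible* if it is $\mathcal O((\log n)^{-A})$ for every $A$. Put

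$$\ell=\log\log n,\qquad\Lambda=(\log n)^{1/4},\qquad N=\lfloor ne^{\ell^2}\rfloor,\qquad m=2^J\asymp ne^{-\Lambda}.$$

For $0\le j\le J$ define

$$Y_j(\eta)=X\big((f^{[2^j]})^\eta\big),\quad V_j=2\sum_{k=1}^{2^j}k|f_k|^2,\quad Z_j=e^{Y_j-V_j/2},\quad S_j=Y_j-V_j .$$

The covariance of the $j$th dyadic block is

$$c_j(\omega)=2\sum_{2^{j-1}<k\le2^j}k|f_k|^2\cos k\omega,\qquad|c_j|\le C,\qquad\|c_j\|_2^2\le C2^{-j}.$$

The high frequencies are collected in

$$h=f^{[N]}-f^{[m]},\qquad W(\eta)=e^{X(h^\eta)}/D_n(e^h),\qquad\varrho(\omega)=\mathbb E[W(0)W(\omega)] .$$

### 6.1. Two decorrelation estimates

**Lemma 6.1.** *Let $\mathcal W$ be $1$, $W(\eta)$ or $W(\eta)W(\eta')$. Uniformly in $\eta,\eta'$ and $v\in\mathcal P(m,\Lambda^{2/5})$,*

$$\mathbb E[e^{X(v)}\mathcal W]=e^{\langle v,v\rangle/2}\,\mathbb E[\mathcal W]\,\big(1+\mathcal O(e^{-\Lambda/2})\big).\tag{6.1}$$

*Moreover,*

$$\varrho\le e^{C\Lambda},\qquad\int(\varrho-1)^2\le n^{-1/2}.\tag{6.2}$$

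*Proof.* Let $u$ be $0$, $h^\eta$ or $h^\eta+h^{\eta'}$. Then $\langle u,v\rangle=0$. Also $\|u-u^{[n]}\|_\infty\le C\ell^2$, so $\mathcal A_n(u-u^{[n]})\le e^{C\ell^2}$. Proposition 5.3 gives (6.1).

By (4.2) and (4.3), $\mathbb EW(0)^4\le e^{C\Lambda}$, which bounds $\varrho$. By stationarity, the Fourier coefficients of $\varrho-1$ are the variances of the Fourier coefficients $W_k$ of $W$. Their sum is at most $e^{C\Lambda}$. So it suffices to show that each is at most $n^{-1+o(1)}$.

Deleting $\theta_j$ changes $W_k$ by $b(\theta_j)$, where

$$b(\theta)=\int e^{-ik\eta}W(\eta)\,a(\theta-\eta)\,d\eta,\qquad a=1-e^{-h}.$$

We have $\|h\|_\infty\le C\Lambda$, $\|h\|_2^2\le C/m$ and $\|h'\|_2^2\le CN$. Therefore, for every $l$,

$$|a_l|\le\frac\kappa m+\int\phi(-h)\le\frac{e^{C\Lambda}}n,\qquad|la_l|\le\kappa+\|h'\|_2\|a\|_2\le e^{C\Lambda}.$$

Bounding $|b|^2$ by its supremum on each of $n$ equal arcs, we find

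$$\sum_j|b(\theta_j)|^2\le C\mathcal N\big(n\|b\|_2^2+n^{-1}\|b'\|_2^2\big)\le e^{C\Lambda}\mathcal N\,\|W\|_{L^2(\mathbb T)}^2/n .$$

Lemma 4.1 and the Cauchy–Schwarz inequality finish the proof. ∎

By Lemma 5.4 and (6.1), the expected total variation of $\nu_n-Z_JW\,d\eta$ is negligible. We may therefore work with $Z_JW\,d\eta$.

Sections 6.2–6.4 use only (6.1) and (6.2). They apply equally to the *Gaussian model*, in which $p_k=\sqrt k\xi_k$ and $W=1$.

### 6.2. The barrier

Put $\tau=\ell^{-10}$ and $j_0=\lceil\ell^{30}\rceil$. Define *checkpoints* $t_1<\dots<t_d=J$ by

$$t_1=1,\qquad t_{i+1}=\min\big(J,\ t_i+\lceil t_i\ell^{-100}\rceil\big).$$

Then $d\le\ell^{102}$, and $j_0$ is a checkpoint. Fix another checkpoint $t_*\in[\Lambda,2\Lambda]$.

Fix a probability density on $[-\frac12,\frac12]$ whose Fourier transform is $\mathcal O(e^{-c\sqrt{|\zeta|}})$. Mollifying with it, we attach to each interval $I\subset[-\ell^2,\ell^2]$ a function $\chi_I$ with values in $[0,1]$. It equals one on $I$, vanishes outside the $\tau$-neighborhood of $I$, and satisfies $|\hat\chi_I(\zeta)|\le C\ell^2e^{-c\sqrt{\tau|\zeta|}}$.

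A *cutoff* is a product $\chi(\eta)=\prod_t\chi_{I_t}(S_t(\eta)/\sqrt t)$ over some set of checkpoints. We write $\bar\chi$ for its average when the increments $S_j-S_{j-1}$ with $j>t_*$ are replaced by independent centered Gaussians of variances $c_j(0)$.

**Lemma 6.2.** *Consider the expectation of a product of one or two factors, each of the form $\chi Z_JW$ or $\bar\chi Z_{t_*}$, evaluated at $\eta$ and $\eta'$. It may be computed as if $(p_k)_{1\le k\le m}$ were $(\sqrt k\xi_k)_{1\le k\le m}$, independent of $W$. The error is at most $e^{-\Lambda^{1/7}}$ times the expectation without cutoffs.*

*Proof.* Insert the Fourier representation of every $\chi_{I_t}$. The total $L^1$ norm of the product of the transforms is at most $e^{\ell^{103}}$. The region where some $|\zeta_t|>\Lambda^{1/3}$ contributes $o(e^{-\Lambda^{1/7}})$ to this norm.

On the remaining region we must evaluate $\mathbb E[e^{X(u+iv)}\mathcal W]$. Here $u\in\mathcal P(m,2\kappa)$ and $v\in\mathcal P(m,Cd\Lambda^{1/3})$. Since $V_t\le Ct$, we also have $\langle v,v\rangle\le Cd^2\Lambda^{2/3}$. Consider the entire function

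$$\lambda\longmapsto e^{-\langle u+\lambda v,\,u+\lambda v\rangle/2}\,\frac{\mathbb E[e^{X(u+\lambda v)}\mathcal W]}{\mathbb E[\mathcal W]}-1 .$$

By (6.1), it is $\mathcal O(e^{-\Lambda/2})$ on $[-2,2]$ and $\mathcal O(e^{2\langle v,v\rangle})$ on the disc $|\lambda|\le2$. The two-constants theorem in the upper half-disc shows that it is $\mathcal O(e^{-c\Lambda})$ at $\lambda=i$. ∎

From now on $\chi$ is the cutoff over the checkpoints $t\ge j_0$, with

$$I_t=[-\ell,\ell]\ \text{ in case (1)},\qquad I_t=[-\ell,-3\tau]\ \text{ in case (2)}.$$

Let $B(\eta)$ be the event that $S_j(\eta)-S_{t_i}(\eta)\le\tau\sqrt{t_i}$ whenever $t_i<j<t_{i+1}$. Let $\bar B(\eta)$ impose this only for $j<t_*$. Define

$$A=\chi\mathbf 1_BZ_JW,\qquad\bar A=\bar\chi\mathbf 1_{\bar B}Z_{t_*}.$$

We have $Z_j=e^{S_j+V_j/2}$. So in both cases the assumption on $V_j$ shows that $A\ne0$ implies

$$Z_j\le\Theta_j:=C2^je^{-\tau\sqrt j/2}\qquad(j_0\le j\le J).\tag{6.3}$$

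Likewise, $\bar A\neq0$ implies (6.3) for $j_0\le j\le t_*$.

An index $j$ with $t_i<j<t_{i+1}$ exists only if $t_i>\ell^{100}$. In that case $\lambda=\ell^{50}/\sqrt{t_i}$ satisfies

$$\lambda\le1,\qquad\lambda^2(V_j-V_{t_i})\le C,\qquad\lambda\tau\sqrt{t_i}=\ell^{40}.\tag{6.4}$$

### 6.3. The first moment

**Lemma 6.3.** *We have $a_n\int(Z_JW-A)\,d\eta\to0$ in probability.*

*Proof.* Weight the expectation by $Z_J(\eta)W(\eta)$. By (6.1), (6.4) and Chernoff's inequality, the event $B^c$ has weight at most $CJe^{-\ell^{40}}$. Similarly, the event that $|S_t|>\ell\sqrt t$ at some checkpoint has weight at most $Cde^{-c\ell^2}$. Both are negligible. This proves case (1).

In case (2), $V_j=2j\log2+\mathcal O(1)$. By (6.1),

$$\mathbb P\big(|Y_j(\eta)|>V_j+\ell^2/2\big)\le C2^{-j}e^{-\ell^2/2}.$$

Take a union bound over $2^jJ^2$ equally spaced points and apply Bernstein's inequality for trigonometric polynomials. With probability tending to one, $S_j(\eta)\le\ell^2$ for all $\eta$ and all $j\le J$.

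Let $\chi^+$ be the cutoff over all checkpoints with $I_t=[-2\ell,\ell^2/\sqrt t]$. It now suffices to show that

$$\mathbb E\big[\chi^+(1-\chi)Z_JW\big]=o(J^{-1/2}).$$

Both $\chi^+$ and $\chi^+\chi$ are cutoffs, so by Lemma 6.2 we may work in the Gaussian model. There, under the weight $Z_J$, we have $S_j=\mathsf B(V_j)$ for a standard Brownian motion $\mathsf B$.

Put $T=V_J$. Outside an event of negligible probability, $\mathsf B$ oscillates by at most $\ell^2/2+\tau\sqrt{t_i}$ between $V_{t_i}$ and $V_{t_{i+1}}$, and by at most $\ell^2$ before $V_{t_1}$. So we must bound the probability that

$$\mathsf B(s)\le2\ell^2+2\tau\sqrt s\ \text{ for all }s\le T,\qquad\mathsf B(s)\ge-3\tau\sqrt s\ \text{ for some }s\in[j_0,T].$$

On this event the process

$$\mathsf R(s)=3\ell^2+2\tau(\sqrt{s\vee1}-1)-\mathsf B(s)$$

stays positive on $[0,T]$, and $\sigma=\inf\{s\ge j_0:\mathsf R(s)\le6\tau\sqrt s\}$ is at most $T$.

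The drift of $\mathsf R$ has squared $L^2$ norm $\tau^2\log T\le C\ell^{-19}$. Hence its Girsanov density is at most $2$ outside an event of negligible probability. We may therefore treat $\mathsf R$ as a Brownian motion started at $3\ell^2$.

A Brownian motion started at $x>0$ stays positive for a time $s$ with probability at most $x/\sqrt s$. By the strong Markov property, the case $\sigma\in[2^i,2^{i+1}]$ with $\sigma\le(1-\tau)T$ contributes at most

$$\frac{3\ell^2}{2^{i/2}}\cdot\frac{C\tau2^{i/2}}{\sqrt{\tau T}}\le C\ell^2\sqrt{\tau/T}.$$

The case $\sigma>(1-\tau)T$ obeys the same bound. Indeed, survival until $T/2$ has probability at most $C\ell^2/\sqrt T$. Given the path up to $T/2$, the variable $\mathsf R((1-\tau)T)$ has density at most $C/\sqrt T$, and the later oscillation has mean at most $C\sqrt{\tau T}$.

There are $\mathcal O(\ell)$ cases, so the total is $\mathcal O(\ell^{-2}T^{-1/2})$. ∎

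### 6.4. The second moment

**Lemma 6.4.** *For continuous $\psi\ge0$ on $\mathbb T$, the quantity $\mathbb E\big(\int\psi\,(A-\bar A)\,d\eta\big)^2$ is negligible.*

*Proof.* A prime denotes evaluation at $\eta'$, and $\omega=\eta-\eta'$. Let $j(\omega)$ be the largest $j\in(j_0,J]$ with $|c_j(\omega)|>j^{-2}$. If there is none, put $j(\omega)=j_0$. By Chebyshev's inequality,

$$|\{\omega:j(\omega)=j\}|\le Cj^42^{-j}\qquad(j>j_0).$$

Call $\omega$ *good* if

$$j(\omega)=j_0\quad\text{and}\quad|\varrho(\omega)-1|+\sum_{t_*<j\le J}|c_j(\omega)|\le2^{-t_*/4}.$$

The second condition fails on a set of measure at most $C2^{-t_*/2}$.

*Pairs that are not good.* We use $(A-\bar A)(A'-\bar A')\le AA'+\bar A\bar A'$. By (6.3) with $j=j(\omega)$, and then (6.1),

$$\mathbb E[AA']\le\Theta_j\,\mathbb E\big[(Z_J/Z_j)Z_J'WW'\big]\le2\Theta_j\,\varrho(\omega)\,e^{\sum_{j<i\le J}c_i(\omega)}\le C\Theta_{j(\omega)}\varrho(\omega).\tag{6.5}$$

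In the same way, using the level $\min(j(\omega),t_*)$, we get $\mathbb E[\bar A\bar A']\le C\Theta_{j(\omega)}$.

The integral of $\Theta_{j(\omega)}$ over the $\omega$ that are not good is at most $CJ^5e^{-\ell^5/2}+C2^{j_0-t_*/2}$. By (6.2), splitting at $j(\omega)=J/4$,

$$\int_{\varrho>2}\Theta_{j(\omega)}\varrho\le e^{C\Lambda}\big(2^{J/4}n^{-1/2}+J^5e^{-\tau\sqrt J/4}\big).$$

Both bounds are negligible.

*Good pairs.* Expand $\mathbb E[(A-\bar A)(A'-\bar A')]$ into four terms. Without cutoffs and indicators, each term is at most $e^{Cj_0}$. By (6.1), (6.4) and Chernoff's inequality, dropping the indicators of $B$ and $\bar B$ changes each term by at most $Je^{Cj_0-\ell^{40}}$. We can then apply Lemma 6.2.

In the Fourier representation of the cutoffs, put $b_j=\sum_{t\ge j}\zeta_t/\sqrt t$, and define $b_j'$ likewise. The Gaussian integrand for the term $AA'$ is

$$\varrho(\omega)\exp\sum_{j=0}^J\Big(-\tfrac12\big(b_j^2+b_j'^2\big)c_j(0)+(1+ib_j)(1+ib_j')\,c_j(\omega)\Big).$$

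The other three terms have the same integrand, except that $\varrho(\omega)$ is replaced by $1$, and $c_j(\omega)$ by $0$ for $j>t_*$. All four integrands are bounded by $e^{Cj_0}$.

As in Lemma 6.2, we may restrict to $|\zeta_t|,|\zeta_t'|\le\Lambda^{1/3}$. There the integrands agree up to a factor $1+\mathcal O(\Lambda2^{-t_*/4})$. Hence the four terms cancel up to a negligible error. ∎

### 6.5. Proof of Theorem 2.2

Fix a continuous $\psi\ge0$. The variable $\mathcal M=\int\psi\bar A\,d\eta$ is a function of $p_1,\dots,p_{2^{t_*}}$. By Lemmas 6.3 and 6.4, applied to the CUE and to the Gaussian model,

$$a_n\big(\nu_n(\psi)-\mathcal M((p_k))\big)\to0,\qquad a_n\big(\mu_m(\psi)-\mathcal M((\sqrt k\xi_k))\big)\to0$$

in probability. Since $2^{t_*}\le n^{1/3}$, the two arguments of $\mathcal M$ can be coupled to agree with probability tending to one. Also $\log m/\log n\to1$. Convergence in law of the integrals of all such $\psi$ implies convergence in law of the random measures. This proves both convergence statements.

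It remains to show $\mathbb E\mu(\mathbb T)=1$ in case (1). Choose $\delta>0$ with $V_j/2\le(1-3\delta)j\log2+C$. Restrict $\mu_{2^J}$ to the set where $Z_j\le K2^{(1-\delta)j}$ for all $j\le J$. By Gaussian tail bounds, the expected mass removed tends to zero as $K\to\infty$, uniformly in $J$. The argument for (6.5), with $j_0$ replaced by $1$, bounds the second moment of the remaining mass by $CK\sum_jj^42^{-\delta j}$. So the total masses are uniformly integrable. ∎

## 7. Gaussian comparison for Hölder symbols

Let $f\in C^\alpha$ with $0<\alpha\le\frac12$. Let $E\subset\mathbb T$ consist of $n^D$ equally spaced points, where $D=\lceil2/\alpha\rceil$. Fix a power of two $q\ge12D/\alpha$, and then a sufficiently small $\epsilon>0$.

We write $a\prec b$ if $a\le n^{C\epsilon}b$ for large $n$, where $C$ depends only on $q$. In this section

$$m=\lfloor n^{1-2\epsilon}\rfloor,\qquad N=2n^{1+\epsilon}.$$

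### 7.1. Truncation

Let $f^*$ retain the frequencies of $f$ with $|k|\le n^{1+\epsilon}$ and $\big||k|-n\big|\ge n^{1-\epsilon}$. Let $\Phi^*$ and $G^*$ be the corresponding fields.

Recall that $\|f-f^{[K]}\|_\infty\le CK^{-\alpha}\log K$. Together with Bernstein's inequality on dyadic blocks and (1.1), this gives

$$\|f-f^*\|_\infty\le Cn^{-\alpha}\log n,\qquad\|(f^*)'\|_\infty\prec n^{1-\alpha},\qquad n\|f-f^*\|_2^2\le Cn^{-\epsilon}.$$

By (4.2), $\mathbb E\exp\big(\pm n^{\epsilon/2}X(f-f^*)\big)\le C$. The Gaussian field satisfies the same bound. Hence

$$\mathbb E\max_E|\Phi_n-\Phi^*|+\mathbb E\max_E|G_n-G^*|\le Cn^{-\epsilon/2}\log n.\tag{7.1}$$

### 7.2. Integration by parts at the microscopic scale

**Proposition 7.1.** *Let $g$ be a trigonometric polynomial whose frequencies satisfy $m<|k|\le N$ and $\big||k|-n\big|\ge n^{1-\epsilon}/2$. There are random variables $T_\eta$, $\eta\in E$, such that*

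$$\mathbb E[X(g)\Psi(\Phi^*)]=\sum_{\eta\in E}\mathbb E\big[T_\eta\,\partial_\eta\Psi(\Phi^*)\big]\qquad\text{for all }\Psi\in C^1(\mathbb R^E),$$

*and*

$$\big\|T_\eta-\operatorname{Cov}(X(g),\Phi^*(\eta))\big\|_q\prec n^{1/2-\alpha}\|g\|_2 .$$

*Proof.* By linearity and conjugation, assume that $g$ has only positive frequencies. Let $\mathcal L=\Delta+\nabla\log|\Omega|^2\cdot\nabla$, so that $\mathbb E[(\mathcal Lu)v]=-\mathbb E[\nabla u\cdot\nabla v]$. We will solve $-\mathcal Lu=X(g)$ and take $T_\eta=\nabla u\cdot\nabla\Phi^*(\eta)$. This gives the identity, and shows that $\mathbb ET_\eta$ is the covariance.

*Solving the equation.* Put $z_j=e^{i\theta_j}$. For $0\le a<n$, replace the exponent $a$ in the determinant $\Omega$ by $a+k$, divide by $\Omega$, and call the result $s_{a,k}$. It vanishes unless $a+k\ge n$. Otherwise it is a character of $U(n)$, up to sign, and

$$-\mathcal Ls_{a,k}=k\,e_{a,k}\,s_{a,k},\qquad e_{a,k}=2a+k-n+1\in\big[\,|n-k|,\ n+k\,\big].$$

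Substitute $\gamma z_j$ for $z_j$ in $\Omega$, multiply by $z_j^k$ and sum over $j$. Together with partial fractions, this gives

$$\sum_a\gamma^as_{a,k}=\sum_jz_j^k\prod_{i\ne j}\frac{\gamma z_j-z_i}{z_j-z_i}=\frac1{\gamma-1}[w^k]\prod_i\frac{\gamma-wz_i}{1-wz_i},$$

where $[w^k]$ extracts a Taylor coefficient. In particular $p_k=\sum_as_{a,k}$. Taking $\gamma=e^{2it}$,

$$\sum_ae^{ite_{a,k}}s_{a,k}=\frac{e^{int}}{2i\sin t}\,[w^k]\prod_j\frac{1-we^{-it}z_j}{1-we^{it}z_j}.\tag{7.2}$$

Choose a smooth function $\varsigma$ supported in $[n^{1-\epsilon}/4,4N]$, equal to $1/v$ on $[n^{1-\epsilon}/2,2N]$, with $|\varsigma^{(l)}(v)|\le C_lv^{-l-1}$. Write $\varsigma(v)=\int_{\mathbb R}\hat\varsigma(t)e^{itv}dt$. For every $l$,

$$|\hat\varsigma(t)|\le C_l\log n\,(1+n^{1-\epsilon}|t|)^{-l}.$$

The solution is $u=\sum_{k,a}g_kk^{-1}\varsigma(e_{a,k})s_{a,k}$. With $r=e^{-1/N}$, put

$$\beta(x)=\sum_k\frac{g_k}{kr^k}e^{ikx},\qquad\lambda_t(\theta)=\log\frac{1-re^{i(\theta-t)}}{1-re^{i(\theta+t)}}=2i\sum_{l\ge1}\frac{r^l\sin lt}le^{il\theta}.$$

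By (7.2) and Cauchy's formula on $|w|=r$,

$$T_\eta=\int_{\mathbb R}\int_{\mathbb T}\frac{\hat\varsigma(t)e^{int}}{2i\sin t}\,\beta(x)\,e^{X(\lambda_t^x)}\,X\big((\lambda_t^x)'\,(f^{*\eta})'\big)\,dx\,dt.\tag{7.3}$$

*Concentration.* By (4.3),

$$\big\|e^{X(\lambda_t^x)}\big\|_{2q}\le\big(2+N\min(|t|,1)\big)^{Cq}.\tag{7.4}$$

Also $|\lambda_t'/\sin t|\le CN^2$. So the range $|t|>n^{2\epsilon-1}$ contributes $\mathcal O(n^{-10}\|g\|_2)$ to (7.3) in $L^q$. Let $T$ be the remaining part.

Put $K(\theta)=(1+n|\theta|)^{-1}$ for $|\theta|\le\pi$. For $|t|\le n^{2\epsilon-1}$ we have

$$|e^{-\lambda_t}-1|\prec K,\qquad|\lambda_t'|\prec|t|\,n^2K^2 .$$

Moreover $\sum_jK(\theta_j-x)\le C\mathcal N\log n$. Deleting $\theta_j$ from the two linear statistics in (7.3) therefore gives

$$|T-T^{(j)}|\prec n^{3-\alpha}\mathcal N\int_{|t|\le n^{2\epsilon-1}}\int_{\mathbb T}\big|\beta(x)e^{X(\lambda_t^x)}\big|\,K(\theta_j-x)\,dx\,dt .$$

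For any function $v$, the Cauchy–Schwarz inequality gives

$$\sum_j\Big(\int|v(x)|K(\theta_j-x)\,dx\Big)^2\prec\mathcal N\|v\|_2^2/n .$$

By Minkowski's inequality and (7.4), the quantity $\Gamma$ of Lemma 4.1 satisfies

$$\|\sqrt\Gamma\|_q\prec n^{3-\alpha}\cdot n^{-1}\cdot n^{-1/2}\,\|\beta\|_2 .$$

Since $\|\beta\|_2\le e\|g\|_2/m$, that lemma finishes the proof. ∎

### 7.3. Stein's identity for the whole field

For $\Psi\in C^3(\mathbb R^E)$ put

$$\|\Psi\|_*=\max_{1\le j\le3}\ \sup_x\sum_{\eta_1,\dots,\eta_j}|\partial_{\eta_1}\cdots\partial_{\eta_j}\Psi(x)| .$$

Let $\mathcal C$ be the common covariance of $\Phi^*$ and $G^*$.

**Proposition 7.2.** *For some $c>0$ and all large $n$,*

$$\Big|\mathbb E\Big[\sum_\eta\Phi^*(\eta)\,\partial_\eta\Psi(\Phi^*)-\sum_{\eta,\eta'}\mathcal C(\eta,\eta')\,\partial_\eta\partial_{\eta'}\Psi(\Phi^*)\Big]\Big|\le n^{-c}\|\Psi\|_* .$$

*Proof.* We will apply Proposition 7.1 to at most $|E|^2$ functions $g$, each with $\|g\|_2\prec n^{-1/2}$. The expected maximum of all the resulting errors $|T_\eta-\mathbb ET_\eta|$ is $\prec|E|^{3/q}n^{-\alpha}$. This is at most $n^{-\alpha/2}$ when $\epsilon$ is small.

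Split the factor $\Phi^*(\eta)$ at frequency $m$. Proposition 7.1 applies directly to the frequencies above $m$, and produces their part of $\mathcal C$.

For $1\le k\le m$ we use the loop equation, which is the infinitesimal form of Johansson's change of variables [Jo]. Integration by parts along $\sum_je^{ik\theta_j}\partial_{\theta_j}$ gives

$$\mathbb E\Big[\Big(np_k+\sum_{l=1}^{k-1}p_lp_{k-l}\Big)H\Big]=i\,\mathbb E\sum_je^{ik\theta_j}\partial_{\theta_j}H .$$

Set $v=\sum_{|k|\le m}i\operatorname{sgn}(k)f_kz^k$, so that $\|v\|_\infty\le C\log n$. Then

$$\mathbb E\big[X((f^{[m]})^\eta)\,\partial_\eta\Psi\big]=\frac1n\sum_{\eta'}\mathbb E\big[X\big(v^\eta(f^{*\eta'})'\big)\,\partial_\eta\partial_{\eta'}\Psi\big]-\mathbb E[Q_\eta\,\partial_\eta\Psi],\tag{7.5}$$

where

$$Q_\eta=\frac2n\operatorname{Re}\sum_{k=1}^mf_ke^{-ik\eta}\sum_{l=1}^{k-1}p_lp_{k-l}.$$

In (7.5), split $f^*$ at frequency $2m$. The lower part of $n^{-1}X(v^\eta(f^{*\eta'})')$ has mean $\sum_{|k|\le m}|k||f_k|^2e^{-ik(\eta-\eta')}$. This is the remaining part of $\mathcal C$. Its standard deviation is at most $Cm\log n/n$. Also $\|Q_\eta\|_2\le Cm/n$.

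For large $n$, each fixed moment of these variables equals its value in the Gaussian model. There they are polynomials of degree at most two, so all their $L^p$ norms are comparable. A union bound with a high moment shows that their fluctuations contribute $\mathcal O(n^{-\epsilon})\|\Psi\|_*$.

The upper part is $X(g_{\eta,\eta'})$, where

$$g_{\eta,\eta'}=n^{-1}v^\eta\big((f^*-f^{[2m]})^{\eta'}\big)'.$$

This function satisfies the hypotheses of Proposition 7.1, and $\|g_{\eta,\eta'}\|_2\prec n^{-1/2}$. After applying that proposition, we are left with

$$\sum_{\eta,\eta',\eta''}\operatorname{Cov}\big(X(g_{\eta,\eta'}),\Phi^*(\eta'')\big)\,\mathbb E[\partial_\eta\partial_{\eta'}\partial_{\eta''}\Psi].$$

We may symmetrize the covariance in $\eta',\eta''$. Writing $\sigma(l)=\min(|l|,n)$, the symmetrized covariance is bounded by

$$\frac Cn\sum_{\substack{k+l+l'=0,\ 0<|k|\le m\\0<|l|,|l'|\le N}}\frac{\big|l\,\sigma(l')\mathbf 1_{|l|>2m}+l'\sigma(l)\mathbf 1_{|l'|>2m}\big|}{|k\,l\,l'|}.$$

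If both indicators equal one, the numerator is $|l(\sigma(l')-\sigma(l))-k\sigma(l)|\le2|kl|$. If exactly one does, then $m<|l|,|l'|\le3m$. In both cases the sum is $\mathcal O(m\log n)$. So this term is $\mathcal O(n^{-\epsilon})\|\Psi\|_*$ as well. ∎

### 7.4. Proof of Theorem 2.4

*Comparison.* Put $\Psi_s(x)=\mathbb E\Psi(\sqrt s\,x+\sqrt{1-s}\,G^*)$, so that $\|\Psi_s\|_*\le\sqrt s\,\|\Psi\|_*$. By Gaussian integration by parts, $2s\frac d{ds}\mathbb E\Psi_s(\Phi^*)$ is the expectation in Proposition 7.2 for $\Psi_s$. Integrating over $s\in[0,1]$,

$$|\mathbb E\Psi(\Phi^*)-\mathbb E\Psi(G^*)|\le n^{-c}\|\Psi\|_* .$$

Take $\Psi(x)=\psi\big(b^{-1}\log\sum_\eta e^{bx_\eta}\big)$ with $b=n^{c/3}$. Then $\|\Psi\|_*\le Cb^2\|\psi\|_{C^3}$. The argument of $\psi$ is within $b^{-1}\log|E|$ of $\max_Ex$. By (7.1), we may replace $\Phi^*,G^*$ by $\Phi_n,G_n$.

Finally,

$$|\Phi_n(\eta)-\Phi_n(\eta')|\le Cn|\eta-\eta'|^\alpha,\qquad\mathbb E|G_n(\eta)-G_n(\eta')|^2\le Cn|\eta-\eta'| .$$

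By the first bound, and by Dudley's inequality for the second, passing from $E$ to $\mathbb T$ changes each maximum by $\mathcal O(1/n)$ in expectation. This proves the first assertion.

*The Gaussian maximum.* We use the results of Ding–Roy–Zeitouni [DRZ, Proposition 1.1 and Theorems 1.2–1.4] in dimension one. Let $(\varphi_u)_{0\le u<L}$ be centered Gaussian vectors with constant variance and maximum $M_L$. Put $m_L=\sqrt2\log L-\frac3{2\sqrt2}\log\log L$.

**(a)** If $\operatorname{Var}\varphi_u\le\log L+A$ and $\mathbb E(\varphi_u-\varphi_v)^2\le2\log_+|u-v|+A$, then $\mathbb EM_L\le m_L+C(A)$.

**(b)** Suppose in addition that the following hold uniformly for $u/L,v/L$ in compact subsets of $(0,1)$.

* The covariance is $\log L-\log_+|u-v|+\mathcal O(1)$.
* For fixed $u-v$, the covariance minus $\log L$ converges to a function of $u-v$.
* For $|u-v|/L$ bounded below, the covariance converges to a continuous function of $(u/L,v/L)$.

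Then $\mathbb EM_L=m_L+\mathcal O(1)$, and $\sqrt2(M_L-m_L)$ converges in law to a standard Gumbel variable plus an independent shift.

Now let $|kf_k|=\kappa$ and $\varphi=G_n/(\sqrt2\kappa)$. Its covariance is

$$C_n(\eta)=\sum_{k\ge1}\frac{\min(k,n)}{k^2}\cos k\eta=\log\min(n,|\eta|^{-1})+\mathcal O(1),\qquad|\eta|\le\pi,$$

which does not depend on $f$. Away from zero, $C_n(\eta)\to-\log|1-e^{i\eta}|$. Moreover $C_n(0)-\log n$ converges, and

$$C_n(0)-C_n(x/n)\to\int_0^\infty\frac{\min(y,1)}{y^2}(1-\cos xy)\,dy .$$

These statements hold for real $n$ as well. Thus (b) applies to the restriction of $\varphi$ to $L=Rn$ equally spaced points, for each fixed integer $R$. Call its maximum $M^{(R)}$. We claim that, for large $R$,

$$0\le\mathbb E\big(\max_{\mathbb T}\varphi-M^{(R)}\big)\le CR^{-1/2}\log R,\tag{7.6}$$

uniformly in large $n$.

Let $\lfloor\eta\rfloor$ be the left endpoint of the grid cell containing $\eta$. On each cell, independently, let $H$ be a standard Gaussian plus an independent Brownian motion run for unit time across the cell. The function $C_n$ is $Cn$-Lipschitz, because the partial sums of $\sum k^{-1}\sin k\eta$ are uniformly bounded. So, with $\delta=CR^{-1/2}$, the increments of $\varphi(\lfloor\cdot\rfloor)+\delta H$ dominate those of $\varphi$ in variance.

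By the Sudakov–Fernique inequality, the expectation in (7.6) is at most

$$\Xi(\delta):=\mathbb E\sup\big(\varphi(\lfloor\cdot\rfloor)+\delta H\big)-\mathbb EM^{(R)} .$$

The function $\Xi$ is convex and $\Xi(0)=0$, so $\Xi(\delta)\le\delta\,\Xi(1)$.

The supremum of $H$ on a cell has the law of $\zeta+|\zeta'|$, for independent standard Gaussians $\zeta,\zeta'$. This is the maximum of two independent Gaussians of variance two. Hence $\sup(\varphi(\lfloor\cdot\rfloor)+H)$ has the law of the maximum of a Gaussian vector of length $2L$. That vector satisfies (a) with $A$ independent of $R$. Therefore

$$\Xi(1)\le m_{2Rn}-\mathbb EM^{(1)}+C\le C\log R,$$

which proves (7.6).

By (b) and (7.6), $\sqrt2(\max\varphi-m_n)$ converges in law. Its limit is the weak limit, as $R\to\infty$, of variables $\mathcal G+\mathcal Y_R$ with independent summands. The $\mathcal Y_R$ are then tight, so the limit has the form $\mathcal G+\mathcal Y$. Since $\sqrt2\,m_n=2\log n-\frac32\log\log n$, the comparison proved above gives the second assertion. ∎
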